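\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sm}{\mathrm{Sm}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
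\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\colim}{colim}

\title[Motivic fibre sequences over a base scheme]{Motivic fibre sequences over a base scheme,\\ and a Kan--Thurston theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $S$ be a noetherian scheme of dimension $d$ with perfect residue fields. We show that motivic localization over $S$ preserves all homotopy pullbacks of a locally trivial map with $d$-connected fibre. For such fibres, Quillen's Theorem B and Puppe's theorem therefore hold inside the motivic homotopy category. This gives James, Freudenthal and Blakers--Massey theorems over $S$, in particular over the integers. For discrete fibres Theorem B fails as badly as it can: over a field, the $\A^1$-invariant sheaves of groups model all connected motivic homotopy types.
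\end{abstract}
\maketitle

\section{Introduction}
Quillen's Theorem B \cite{qui73} says that when a category $\CC$ acts on a family of spaces by weak equivalences, each member of the family is a homotopy fibre of the map from the homotopy colimit to $B\CC$. Moerdijk and Nuiten \cite{mn18} extended it to simplicial presheaves on any site, and to actions by the equivalences of any left Bousfield localization. They singled out $\A^1$-homotopy theory as a place where this should be useful. However, as they point out, their homotopy fibre is formed \emph{before} localizing. For long exact sequences of $\A^1$-homotopy sheaves one needs the fibre formed \emph{after} localizing, and motivic localization is not left exact.

Over a perfect field, the two fibres are compared by a theorem of Morel \cite[Theorem 6.53]{mor12}, which applies for instance when the base of the fibration is simply connected. Much of unstable motivic homotopy theory rests on it. Its axiomatic version \cite[Theorem 2.3.3]{aww17} assumes that localization preserves connectivity, and Ayoub \cite{ayo06} showed that this fails over some base schemes of dimension two. Over a general base there are results for fibrations whose base satisfies affine excision and homotopy invariance \cite{ahw18}, and Bouis and Kundu \cite{bk25} have recently proved that localization loses at most $\dim S$ degrees of connectivity. In another direction, Wendt \cite{wen13}, following Berrick and Dror Farjoun \cite{bf03}, gave a criterion over a field that involves only the fibre $F$: it suffices that the sheaf of homotopy classes of motivic self-equivalences of $F$ be strongly $\A^1$-invariant.

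In this paper we compare the two fibres over a noetherian scheme $S$ of dimension $d$ with perfect residue fields. Examples are spectra of rings of integers and finite-dimensional noetherian $\mathbb{Q}$-schemes. Our main result, Theorem \ref{thm:main}, says that \emph{motivic localization preserves every homotopy pullback of a locally trivial map with $d$-connected fibre}. Nothing is assumed about the base of the map or about its structure group. Combined with the theorem of Moerdijk and Nuiten, it gives Theorem B with motivic homotopy fibres. It also gives a motivic form of Puppe's theorem \cite{pup74} (Example \ref{ex:puppe}) and shows that localization commutes with loop spaces of $(d+1)$-connected sheaves (Example \ref{ex:loops}). The James, Freudenthal and Blakers--Massey theorems, for which see \cite{mor12, aww17, ww19} in the case of a perfect field, thus extend to $S$ with a shift by $d$ (Examples \ref{ex:loops} and \ref{ex:bm}).

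Some hypothesis on the fibre is needed even over a field. Indeed, there are $\A^1$-invariant sheaves of groups whose classifying space is not $\A^1$-invariant \cite{cho14}, and for this reason motivic spaces do not form an $\infty$-topos \cite[Proposition 4.12]{rs18}. Our second result, Theorem \ref{thm:kt}, determines the extent of this failure: \emph{every pointed connected sheaf is motivically equivalent to the classifying space of an $\A^1$-invariant sheaf of discrete groups}. In fact, the homotopy theory of pointed connected motivic spaces is a localization of the ordinary category of such sheaves of groups. This is an analogue of the theorem of Kan and Thurston \cite{kt76}, with motivic equivalences in place of homology equivalences.

Two questions remain open here. We do not treat imperfect residue fields, and for $d>0$ we do not show that the bound in the main theorem is optimal (see Remark \ref{rem:bound}).

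Section \ref{sec:bundles} collects standard facts about motivic spaces and bundles, and Section \ref{sec:conn} adapts the connectivity estimates of \cite{bk25} to maps. Section \ref{sec:field} proves what we need over the residue fields. The main theorem is proved in Section \ref{sec:main} and the Kan--Thurston theorem in Section \ref{sec:kt}, which is independent of Sections \ref{sec:conn}--\ref{sec:main}. Section \ref{sec:ex} contains the applications.

\section{Motivic spaces and bundles}\label{sec:bundles}
Throughout, $S$ is a noetherian scheme of Krull dimension at most $d<\infty$ whose residue fields are perfect. We take $S$ to be reduced, which does not change its motivic homotopy category. A \emph{sheaf} is a Nisnevich sheaf of spaces on $\Sm_S$, and all limits and colimits are homotopy limits and colimits. Sheaves of sets and of groups are understood to be discrete.

We evaluate sheaves on essentially smooth schemes in the usual way; by these we mean noetherian cofiltered limits of smooth $S$-schemes with affine \'etale transition maps. Equivalences and connectivity can be tested on the henselian local ones, and every sheaf is the limit of its Postnikov tower. A space is \emph{$n$-connective} if it is $(n-1)$-connected, and a map is $n$-connective if its fibres are.

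A sheaf is \emph{motivic} if it is $\A^1$-invariant, and $L$ denotes the reflection onto the motivic sheaves. We will use the following facts.
\begin{enumerate}[label=(\alph*), leftmargin=*]
\item $L$ is the colimit of the iterates of the sheafified singular construction, where $\Sing Y(U)=|Y(\Delta^\bullet\times U)|$. It preserves finite products and connected sheaves \cite[\S 2.3]{mv99}, \cite[Proposition 2.5]{bk25}.
\item If $A\to C$ is a map of motivic spaces and $B\to C$ is any map, then $L(A\times_C B)\simeq A\times_C LB$ \cite[Proposition 3.15]{hoy17}.
\item If $i\colon Z\to S$ is a closed immersion and $Y$ is a pointed motivic space which is contractible over $S\setminus Z$, then $Y\simeq i_*Li^*Y$ \cite[\S 3, Theorem 2.21]{mv99}.
\item The inverse image of sheaves along $S'\to S$ preserves colimits, finite products and motivic equivalences. A pointed connected sheaf is the bar construction of a group object, and a sheaf over it is the bar construction of an action on its fibre. Hence inverse images preserve pointed connected sheaves and fibre sequences over them.
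\item Every smooth $S$-scheme is covered by open subschemes that embed in a torus $\Gm^N$. These are motivic, because $S$ is reduced.
\end{enumerate}

Call a map $E\to B$ \emph{motivic} if $E\to E^{\A^1}\times_{B^{\A^1}}B$ is an equivalence. This condition is local on $B$ and stable under composition. Fibrewise localization factors any map as a motivic equivalence $E\to L_BE$ followed by a motivic map $L_BE\to B$, compatibly with base change in $B$ \cite{wen13, abfj20}. In particular $L_B(F\times B)=LF\times B$, and $L_BE=LE$ if $B$ is motivic.

An \emph{$F$-bundle} is a map $E\to B$ whose pullback to any $U\in\Sm_S$ is Nisnevich locally equivalent to $F\times U\to U$. Such maps are classified by the sheaf $B\Aut(F)$. Any map to a pointed connected sheaf is a bundle, and a bundle with motivic base and fibre has a motivic total space. For a motivic space $F$, we call $E\to B$ a \emph{weak $F$-bundle} if $L_BE\to B$ is an $F$-bundle. Thus an $F_0$-bundle is a weak $LF_0$-bundle.

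\begin{lemma}[{cf.\ \cite{bf03, wen13}}]\label{lem:pullback}
Let $F$ be a motivic space for which $B\Aut(F)$ is motivic, and let $E\to B$ be a weak $F$-bundle. Then $L(B'\times_B E)\simeq LB'\times_{LB}LE$ for every map $B'\to B$.
\end{lemma}
\begin{proof}
We may replace $E$ by $L_BE$. Its classifying map extends over $LB$, so $E=B\times_{LB}E'$ for an $F$-bundle $E'\to LB$. The sheaf $E'$ is motivic, and (b) gives $L(B'\times_BE)\simeq LB'\times_{LB}E'$. Taking $B'=B$ shows that $E'=LE$.
\end{proof}

A torsor or bundle on $\A^1\times U$ is \emph{extended} if it is pulled back from $U$.

\begin{lemma}\label{lem:BG}
\textup{(i)} The base point component of a pointed motivic space is motivic.

\textup{(ii)} For a group object $G$ in motivic spaces, $BG$ is motivic if and only if all $G$-torsors on $\A^1\times U$ are extended, for all $U\in\Sm_S$.
\end{lemma}
\begin{proof}
(i) A section over $\A^1\times U$ is pulled back from its restriction to $0\times U$. If the section lies in the base point component, so does this restriction.

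(ii) The automorphisms of a torsor on $U$ form a $G$-bundle over $U$, which is a motivic map. So $BG(U)\to BG(\A^1\times U)$ is always an inclusion of components.
\end{proof}

Part (ii) applies to $G=\Aut(F)$ for a motivic space $F$, since $\Aut(F)$ is a limit of powers of $F^F$.

\section{Connectivity over a base}\label{sec:conn}
The following notion is a relative form of Ayoub's weak connectivity, which is called perverse connectivity in \cite{bk25}.

\begin{definition}
A map $E\to B$ of presheaves is \emph{weakly $n$-connective} if $E(V)\to B(V)$ is $(n-\dim V)$-connective for every henselian local essentially smooth $V$. A sheaf $F$ is weakly $n$-connective if $F\to\ast$ is.
\end{definition}

\begin{lemma}\label{lem:weak}
Let $f\colon E\to B$ be a weakly $n$-connective map of sheaves.
\begin{enumerate}[label=\textup{(\roman*)}, leftmargin=*]
\item $E(V)\to B(V)$ is $(n-\dim V)$-connective for every essentially smooth $V$.
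\item $Lf$ is weakly $n$-connective.
\end{enumerate}
\end{lemma}
\begin{proof}
A sheaf on the small Nisnevich site of $V$ whose stalks over each point $x$ are $(n-\dim\mathcal{O}_{V,x})$-connective has an $(n-\dim V)$-connective space of sections \cite[Theorem 3.30]{cm21}; see also \cite[Theorem 2.4]{bk25}. Applying this to the fibre of $f$ over a point of $B(V)$ gives (i).

By (i), the map $E(\Delta^m\times V)\to B(\Delta^m\times V)$ is $(n-\dim V-m)$-connective. A map of simplicial spaces that is $(c-m)$-connective in each degree $m$ has a $c$-connective realization \cite[Lemma 2.4]{erw19}. So $\Sing f$ is weakly $n$-connective. This property is preserved by sheafification and by filtered colimits, and (ii) follows from (a).
\end{proof}

The first part of the next lemma is a case of \cite[Proposition 3.6]{bk25}. We include a proof since we also need the second part.

\begin{lemma}\label{lem:gersten}
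Let $Y$ be a pointed motivic space and let $V$ be henselian local and essentially smooth, with closed point over $s\in S$. Let $\phi\in\mathcal{O}(V)$ be nonzero on the fibre $V_s$.
\begin{enumerate}[label=\textup{(\roman*)}, leftmargin=*]
\item The map $\pi_0Y(V)\to\pi_0Y(V[1/\phi])$ has trivial kernel.
\item If $S$ is the spectrum of a field and $\varpi$ is a regular parameter of $V$ not dividing $\phi$, then $\pi_0Y(V[1/\varpi])\to\pi_0Y(V[1/\varpi\phi])$ has trivial kernel.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\phi$ is not a unit. The residue field $\kappa$ of $V$ has a separating transcendence basis over the perfect field $k(s)$. Lift it to $V$, and let $x_1,\dots,x_c$ lift a regular system of parameters of $V_s$. Together these are \'etale coordinates. They identify $V$ with the henselization of $\A^c_T$ at the origin of the closed fibre, where $T$ is henselian local and essentially smooth with residue field $\kappa$. After a substitution $x_i\mapsto x_i+x_c^{a_i}$ for $i<c$, the function $\phi$ is nonzero on the $x_c$-axis of $V_s$. In case (ii) we can take $x_1=\varpi$ and leave it unchanged.

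Let $W$ be the henselization of $\A^{c-1}_T$ at the origin. Descend $\phi$, and an element $y$ of the kernel together with its trivialization, to an \'etale neighbourhood $V_0$ of the origin in $\A^1_W$. The zero scheme of $\phi$ is quasi-finite over $W$ at the origin. After shrinking $V_0$ it is therefore a finite local $W$-scheme $C$. The map $C\to\A^1_W$ is finite and unramified with trivial residue field extension, so it is a closed immersion. After shrinking $V_0$ again, $C$ is the full preimage of its image.

Now $V_0$ and $\A^1_W\setminus C$ form a Nisnevich square, so $y$ glues with the base point to a point of $Y(\A^1_W)$. This point is trivial along the section $x_c=1$, which misses $C$. By $\A^1$-invariance it is trivial, and hence so is $y$. For (ii), argue in the same way with the restriction of the square to $W[1/\varpi]$.
\end{proof}

For $V$ as in the lemma, let $V_\eta$ be its localization at the generic point of $V_s$. It has dimension $\dim\mathcal{O}_{S,s}\leq d$. Applying (i) to the iterated loop spaces of $Y$ gives the following.

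\begin{corollary}\label{cor:conn}
A pointed motivic space $Y$ is $m$-connective if all the spaces $Y(V_\eta)$ are. In particular, if $Y$ is weakly $n$-connective then it is $(n-d)$-connective.
\end{corollary}

\section{Strongly invariant sheaves of groups}\label{sec:field}
In this section $S=\Spec k$ for a perfect field $k$. A sheaf of groups $H$ is \emph{strongly invariant} if $BH$ is motivic. We use two theorems of Morel \cite[Theorems 6.1 and 5.46]{mor12}, for which see also \cite{bac24}. The homotopy sheaves $\pi_n$, $n\geq1$, of a pointed motivic space are strongly invariant; and if $A$ is abelian and strongly invariant, then all $K(A,n)$ are motivic.

By Lemma \ref{lem:BG}(i), strongly invariant sheaves are closed under fibre products, and under passage from $H$ to the sheaf $H^A$ of maps out of any sheaf of sets $A$. By Lemma \ref{lem:gersten}(i), restriction to a dense open subscheme is injective for every $\A^1$-invariant sheaf of groups.

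Our aim is to show that $\Aut(H)$ and $\Out(H)$ are strongly invariant when $H$ is. A \emph{pair} $(X,\varpi)$ is a smooth scheme with a function whose zero scheme $D$ is a smooth divisor. A map of pairs is a map of schemes compatible with the functions. A section $\Gamma$ of a sheaf over $\Gm\times X$ gives a section $\Gamma(\varpi)$ over $X\setminus D$, by restriction to the graph of $\varpi$, and a section $\Gamma|_D$ over $\Gm\times D$. A section over $\Gm\times D$ is \emph{constant} if it comes from $D$.

\begin{definition}
A \emph{specialization} on an $\A^1$-invariant sheaf of groups $G$ is a homomorphism $\spe\colon G(X\setminus D)\to G(\Gm\times D)$, natural in the pair, with the following property. An element $\gamma$ extends over $X$ if and only if $\spe(\gamma)$ is constant, and then $\spe(\gamma)$ is the restriction of the extension to $D$.
\end{definition}

\begin{lemma}\label{lem:sp}
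Every strongly invariant $H$ has a specialization satisfying $\spe(\Gamma(\varpi))=\Gamma|_D$. It commutes with every map of sheaves of \emph{sets} between strongly invariant sheaves.
\end{lemma}
\begin{proof}
The $H$-torsors on $X$ with a section over $X\setminus D$ are classified by pointed maps $X/(X\setminus D)\to BH$. By homotopy purity \cite[\S 3, Theorem 2.23]{mv99}, their set of isomorphism classes is identified, naturally in the pair, with
\[
H_{-1}(D)=\pi_0\Map_*\big((\A^1/\Gm)\wedge D_+,BH\big).
\]
Regarding $\gamma$ as a section of the trivial torsor gives a map $\partial\colon H(X\setminus D)\to H_{-1}(D)$ whose nonempty fibres are the cosets $H(X)\gamma$. For the pair $(\A^1\times X,u)$, where $u$ is the coordinate, $\partial$ is surjective: a torsor on $\A^1\times X$ with a section along $u=1$ is trivial. Naturality for the graph of $\varpi$ and for the inclusion of $\A^1\times D$ gives
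\begin{equation}\label{eq:res}
\partial(\Gamma(\varpi))=(\partial\Gamma)|_D=\partial(\Gamma|_D).
\end{equation}
We draw three conclusions.

First, Nisnevich locally on $X$ every $\gamma$ has the form $\Gamma(\varpi)$. Indeed, near a point of $D$ we may assume that $D\to X$ has a retraction. Then $\partial\gamma=(\partial\Gamma)|_D$ for some $\Gamma$. So $\gamma=a\Gamma(\varpi)$ with $a\in H(X)$, and we replace $\Gamma$ by $a\Gamma$.

Second, by \eqref{eq:res}, $\Gamma(\varpi)$ extends over $X$ if and only if $\Gamma|_D$ extends over $\A^1\times D$, that is, if and only if $\Gamma|_D$ is a constant $c\in H(D)$.

Third, in this case the extension restricts to $c$ on $D$. To see this, consider the smooth scheme $X'=\{uw=\varpi\}\subseteq\A^2\times X$. Then $(X',u)$ is a pair mapping to $(\A^1\times X,u)$, and its divisor $\{u=0\}\cong\A^1\times D$ lies over $D$. Since $(\partial\Gamma)|_D$ is trivial, the pullback of $\Gamma$ extends to some $\Gamma'\in H(X')$. On $\{w=0\}\cong\A^1\times D$ it equals $c$. By $\A^1$-invariance it then equals $c$ on $\{u=0\}$ as well. On $\{w=1\}\cong X$ it is the extension of $\Gamma(\varpi)$, which proves the claim.

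The last two conclusions show that $\Gamma(\varpi)=1$ implies $\Gamma|_D=1$. So the local formula $\spe(\Gamma(\varpi))=\Gamma|_D$ is well defined, glues, and gives a specialization. The formula does not involve the group law, whence the last assertion.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $G$ be an $\A^1$-invariant sheaf of groups with a specialization, and let $U$ be smooth and connected. A $G$-torsor $\cT$ on $\A^1\times U$ which is trivial on $\A^1_{k(U)}$ is extended.
\end{lemma}
\begin{proof}
A section $e$ of $\cT$ along $0\times U$ has at most one extension to $\A^1\times U$. It suffices to show that, locally on $U$, such extensions exist. So fix $e$, and let $U'$ be the largest open subscheme over which it extends to a section $\sigma$. By assumption $U'$ is dense. Suppose that $U'\neq U$. Shrinking $U$ around a generic point of the complement, we may assume that the complement is smooth and lies in the divisor $D_0$ of a pair $(U,\varpi)$.

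Consider the pair $(\A^1\times U,\varpi)$. Locally on $\A^1\times U$ choose a section $\tau$ of $\cT$, and write $\sigma=\tau\gamma$ away from the divisor. The element $\spe(\gamma)(1)^{-1}\spe(\gamma)$, in which the first factor is the value at $1\in\Gm$, does not depend on $\tau$. These elements therefore glue to some $c\in G(\Gm\times\A^1\times D_0)$. Since $e$ is defined on all of $U$, naturality shows that $c$ is trivial over $0\in\A^1$. Hence $c=1$. So each $\gamma$ extends, and $\sigma$ extends over $\A^1\times U$, a contradiction.
\end{proof}

For abelian $H$ the next result is contained in \cite{wit26}, where images of homomorphisms are treated as well.

\begin{proposition}\label{prop:quotient}
If $H$ and a normal subgroup $N\subseteq H$ are strongly invariant, then so is $Q=H/N$.
\end{proposition}
\begin{proof}
The sheaf $Q$ is $\A^1$-invariant, being the fibre of $BN\to BH$. Let $K/k$ be a finitely generated field. The lifts to $H$ of a $Q$-torsor on $\A^1_K$ form a connected sheaf on a scheme of dimension one, which has a section. So the torsor is trivial. By Lemmas \ref{lem:generic} and \ref{lem:BG}(ii) it remains to construct a specialization on $Q$.

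Let $q\in Q(X\setminus D)$. Its lifts form an $N$-torsor on $X\setminus D$, which is generically trivial. By Lemma \ref{lem:gersten}(ii), $q$ lifts to some $h\in H(X\setminus D)$ after passing to a Nisnevich cover \emph{of $X$}. The specializations of $N$ and $H$ are compatible, so the image of $\spe(h)$ in $Q(\Gm\times D)$ does not depend on $h$. This defines a natural homomorphism $\spe$ for $Q$, which has the required value on $Q(X)$.

Suppose that $\spe(q)$ is constant. Then $n=\spe(h)\spe(h)(1)^{-1}$ lies in $N(\Gm\times D)$. Locally it extends to some $\Gamma\in N(\Gm\times X)$, by means of a retraction $X\to D$. The lift $\Gamma(\varpi)^{-1}h$ of $q$ has constant specialization. So it extends over $X$, and hence so does $q$.
\end{proof}

\begin{proposition}\label{prop:law}
Let $H$ and $H'$ be strongly invariant, and let $G\subseteq H$ be the equalizer of two maps of sheaves of sets $H\rightrightarrows H'$. Let $\mu\colon H\times H\to H$ be a map of sheaves of sets which restricts to a group law on $G$. Then $(G,\mu)$ is strongly invariant.
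\end{proposition}
\begin{proof}
The sheaf $G$ is $\A^1$-invariant. By the last part of Lemma \ref{lem:sp}, the specialization of $H$ preserves $G$ and commutes with $\mu$. A section of $H$ which lies in $G$ over a dense open subscheme lies in $G$. So we obtain a specialization on $(G,\mu)$. By Lemma \ref{lem:generic} it suffices to show that every $G$-torsor $\cT$ on $\A^1_K$ is trivial, for $K/k$ finitely generated.

\emph{Reduction to one point.} The torsor has a section $\sigma$ away from finitely many closed points $z_1,\dots,z_r$. Use $\sigma$ to glue the restriction of $\cT$ to the complement of $z_1,\dots,z_{r-1}$ with the trivial torsor on the complement of $z_r$. A global section of this new torsor gives a section of $\cT$ away from $z_1,\dots,z_{r-1}$. So we can remove the points one at a time, and it is enough to treat a single point $z=\Spec K'$. Let $f(t)$ be its minimal polynomial.

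Let $V$ be the henselization of $\A^1_K$ at $z$. Choose a section $\tau$ of $\cT$ on $V$, write $\sigma=\tau\gamma$ on $V\setminus z$, and put $g=\spe(\gamma)\in G(\Gm\times z)$, computed for the pair $(V,f)$. As $k$ is perfect, there is a retraction $V\to z$ over $k$. Any such retraction gives an element $g(f)\in G(V\setminus z)$ with specialization $g$. Then $\gamma\, g(f)^{-1}$ extends over $V$, and after changing $\tau$ we have
\begin{equation}\label{eq:normal}
\sigma=\tau\cdot g(f).
\end{equation}

\emph{Rational points.} If $K'=K$, use the retraction $\A^1_K\to z$. Then $g(f)$ is defined on $\A^1_K\setminus z$, and $\sigma g(f)^{-1}$ is a global section.

\emph{Separable points.} We use induction on the degree of $z$, for all $K$ at once. Let $z$ be separable of degree greater than one. For a finite \'etale $K$-scheme $W$ and $h_0\in H(k)$, all $H$-torsors on $\A^1_W$ are trivial. So $\partial$ is a bijection
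\[
\{h\in H(\A^1_W\setminus z_W): h(0)=h_0\}\cong H_{-1}(z\times_KW),
\]
natural in $W$. The \v{C}ech nerve of $z\to\Spec K$ splits after multiplying by $z$. Hence the right-hand side satisfies descent along $K\to K'$, and so does the left-hand side. The same holds for $H'$. It follows that sections of $G$ over $\A^1_W\setminus z_W$ whose value at $0$ is the unit of $G$ satisfy descent along $K\to K'$.

The points of $z_{K'}$ are separable of smaller degree, so $\cT$ is trivial over $K'$. It has a unique section $\sigma'$ on $\A^1_{K'}$ with $\sigma'(0)=\sigma(0)$. Write $\sigma'=\sigma g'$. By uniqueness, the two pullbacks of $g'$ to $K'\otimes_KK'$ agree, so $g'$ is defined over $K$. The section $\sigma g'$ of $\cT$ extends over $z$, because $V$ is also a henselization of $\A^1_{K'}$.

\emph{Inseparable points.} Here $f'=0$. Let $R$ be the henselization of $K[\lambda]$ at $\lambda=0$, and let $C\subseteq\A^1_R$ be the zero scheme of $f+\lambda t$. It is a finite local $R$-scheme with \'etale generic fibre. The henselization $\widetilde V$ of $\A^1_R$ at $z$ is a limit of Nisnevich neighbourhoods of $C$. Choose a retraction $\widetilde V\to z$ over $k$, and glue the trivial torsors on $\widetilde V$ and $\A^1_R\setminus C$ by $g(f+\lambda t)$. By \eqref{eq:normal} the resulting torsor restricts to $\cT$ at $\lambda=0$. Its generic fibre is trivial by the separable case. By Lemma \ref{lem:generic}, applied to a smooth model of $R$, it is extended. So $\cT$ is trivial.
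\end{proof}

\begin{corollary}\label{cor:aut}
If $H$ is strongly invariant, then so are $\Aut(H)$, $\Out(H)$ and the centre $Z(H)$.
\end{corollary}
\begin{proof}
Embed $\Aut(H)$ in $H^H\times H^H$ as the pairs $(a,b)$ such that $a(xy)=a(x)a(y)$ and $ab=ba=\mathrm{id}$. This is the equalizer of two maps to $H^{H\times H}\times H^H\times H^H$, and the group law is the restriction of $((a,b),(a',b'))\mapsto(aa',b'b)$. So Proposition \ref{prop:law} applies. The centre is the kernel of $H\to\Aut(H)$. Proposition \ref{prop:quotient} then applies first to $H/Z(H)$ and next to $\Out(H)$.
\end{proof}

We can now verify Wendt's condition for connected fibres.

\begin{proposition}\label{prop:field}
For a connected motivic space $F$ over $k$, the sheaf $B\Aut(F)$ is motivic. Hence $L$ preserves fibre sequences of sheaves over $k$ with connected base and connected fibre.
\end{proposition}
\begin{proof}
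If $F=BH$, then $B\Aut(F)$ is a $K(Z(H),2)$-bundle over $B\Out(H)$. If $F=K(A,n)$ with $n\geq 2$, it is a $K(A,n+1)$-bundle over $B\Aut(A)$. In both cases it is motivic by Corollary \ref{cor:aut}.

In general choose a point in $F(k)$, and let $E\to\A^1\times U$ be an $F$-bundle. In its relative Postnikov tower, $E_0=\A^1\times U$ and $E_n\to E_{n-1}$ is a $K(\pi_nF,n)$-bundle. Suppose that $E_{n-1}\simeq\A^1\times T_{n-1}$. The classifying map of this bundle has a motivic target, so it factors through $T_{n-1}$. Thus $E_n\to E_{n-1}$ is the product of $\A^1$ with a map $T_n\to T_{n-1}$. In the limit $E\simeq\A^1\times\lim T_n$ is extended, and Lemma \ref{lem:BG}(ii) applies. The second assertion follows from (a) and Lemma \ref{lem:pullback}.
\end{proof}

\section{The main theorem}\label{sec:main}
We return to a general base $S$, and recall the setting of \cite{mn18}. Let $\CC$ be a category object in simplicial presheaves on $\Sm_S$, acting on a simplicial presheaf $X$ along a map $p\colon X\to\ob(\CC)$. Write $X_\CC$ for the action category and $X(c)$ for the strict pullback of $X$ along a simplex $c\colon U\times\Delta[n]\to\ob(\CC)$. The action is \emph{by motivic equivalences} if every simplex $c\to c'$ of morphisms induces a motivic equivalence $X(c)\to X(c')$. If so, and if $p$ is a local fibration, then \cite[Theorem 5.1]{mn18} says that for every vertex $c$ the map
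\begin{equation}\label{eq:mn}
X(c)\longrightarrow U\times_{B\CC}BX_\CC
\end{equation}
to the unlocalized homotopy pullback is a motivic equivalence.

\begin{theorem}\label{thm:main}
Let $F$ be a weakly $(d+1)$-connective motivic space over $S$, for instance the localization of a $d$-connected sheaf.
\begin{enumerate}[label=\textup{(\roman*)}, leftmargin=*]
\item The sheaf $B\Aut(F)$ is motivic.
\item For every weak $F$-bundle $E\to B$ and every map $B'\to B$, the map $L(B'\times_BE)\to LB'\times_{LB}LE$ is an equivalence.
\item Let $\CC$ act on $X$ by motivic equivalences, and suppose that $p$ is a local fibration and a weak $F$-bundle. Then for every vertex $c\colon U\to\ob(\CC)$ the square
\[
\xymatrix{X(c)\ar[r]\ar[d] & BX_\CC\ar[d]\\ U\ar[r]^-c & B\CC}
\]
is a homotopy pullback in the motivic model structure.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:bound}
If $\CC$ is a monoid, then $p$ is automatically a weak $LX$-bundle. For $d=0$ the hypothesis on $F$ cannot be dropped, by Theorem \ref{thm:kt}. Over a general base it cannot be weakened to connectedness. Otherwise $L$ would commute with $\Omega$ on simply connected sheaves, and so by (a) it would preserve connectivity, contradicting \cite{ayo06}.
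\end{remark}

The proof reduces to the residue fields by means of the following lemma. We write $s^*$ for the inverse image along $\Spec k(s)\to S$.

\begin{lemma}\label{lem:points}
Let $f\colon F\to F'$ be a pointed map between weakly $(d+1)$-connective motivic spaces. If $Ls^*f$ is an equivalence for every $s\in S$, then $f$ is an equivalence.
\end{lemma}
\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. We may assume that $S$ is local. Let $i\colon\Spec k\to S$ be the closed point $s$ and $j\colon S'\to S$ its complement. Then $j^*f$ is an equivalence by induction. Both $F$ and $F'$ are connected by Corollary \ref{cor:conn}, so we must show that the fibre $\Phi$ of $f$ is contractible. By (c) we have $\Phi\simeq i_*Li^*\Phi$.

It suffices to show that $\Phi$ is connected. Indeed, $i^*\Phi\to i^*F\to i^*F'$ is then a fibre sequence of connected sheaves by (d). By Proposition \ref{prop:field}, $Li^*\Phi$ is the fibre of the equivalence $Li^*f$.

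Let $\Psi$ be the fibre of $F\to j_*j^*F$, and define $\Psi'$ likewise. For $V_\eta$ as in Corollary \ref{cor:conn}, the scheme $V_\eta\times_SS'$ has dimension at most $d-1$. By Lemma \ref{lem:weak}(i) and that corollary, $j_*j^*F$ is simply connected. So $\Psi$ is connected and $\pi_1\Psi\to\pi_1F$ is surjective, and the same holds for $F'$. Moreover, $\Phi$ is the fibre of $\Psi\to\Psi'$.

By (c), $\Psi\to\Psi'$ is the direct image of a map $Y\to Y'$ of pointed motivic spaces over $k$. The stalk of a direct image $i_*A$ at a henselian local scheme $V$ is $A(V_s)$, and every henselian local essentially smooth $k$-scheme is of the form $V_s$. So $i_*$ commutes with homotopy sheaves, images and quotients, and it is conservative. In particular $Y$ and $Y'$ are connected. Put $H=\pi_1Y'$ and let $N\subseteq H$ be the image of $\pi_1Y$. Both are strongly invariant, the second by Proposition \ref{prop:quotient}. We have to show that $N=H$.

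Let $N_0$ be the preimage of $N^H$ under the homomorphism $H\to H^H$ sending $x$ to $(h\mapsto hxh^{-1})$. It is strongly invariant, normal in $H$ and contained in $N$. Let $M$ be the kernel of the surjection $i_*H=\pi_1\Psi'\to\pi_1F'$. The boundary map $\pi_1\Psi'\to\pi_0\Phi$ is trivial on $M$, so $M\subseteq i_*N$.

In fact $M\subseteq i_*N_0$. To see this, let $x\in M(U)$ with $U$ smooth affine, and consider a map $V_s\to U_s$ and an element $h\in H(V_s)$, where $V$ is henselian local. Since $U$ is smooth, the map lifts to $V\to U$. Since $M$ is normal, $hxh^{-1}$ lies in $M(V)\subseteq N(V_s)$, as required.

We thus obtain a surjection $\rho\colon\pi_1F'\to i_*(H/N_0)$. Its composite with $\pi_1F\to\pi_1F'$ lands in $i_*(N/N_0)$, because $\pi_1\Psi\to\pi_1F$ is surjective. For a strongly invariant $\Pi$ over $k$, homomorphisms $\pi_1F\to i_*\Pi$ correspond to pointed maps $F\to i_*B\Pi$, that is, to pointed maps $Li^*F\to B\Pi$. The same holds for $F'$, so
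\[
\Hom(\pi_1F',i_*\Pi)\longrightarrow\Hom(\pi_1F,i_*\Pi)
\]
is bijective. By Proposition \ref{prop:quotient} this applies to $\Pi=N/N_0$ and to $\Pi=H/N_0$. It follows that $\rho$ itself lands in $i_*(N/N_0)$. Hence $N=H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The localization of a $d$-connected sheaf is weakly $(d+1)$-connective by Lemma \ref{lem:weak}(ii).

(i) The assertion is Nisnevich local on $S$, and $F$ has a section over each henselian local scheme of $S$. So we may assume that $F$ is pointed. Put $B=B\Aut(F)$ and let $E\to B$ be the universal bundle. Localizing gives a map of fibre sequences with connected bases
\[
\xymatrix{F\ar[r]\ar[d]_f & E\ar[r]\ar[d] & B\ar[d]\\ F'\ar[r] & LE\ar[r] & LB.}
\]
The map $E\to B$ is weakly $(d+1)$-connective. By Lemma \ref{lem:weak}(ii) so is $LE\to LB$, and hence so is the motivic space $F'$. In particular $F$ and $F'$ are connected.

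Let $s\in S$. By (d) and Proposition \ref{prop:field}, the functor $Ls^*$ takes both rows to fibre sequences. It inverts the middle and right vertical maps, so it inverts $f$. By Lemma \ref{lem:points}, $f$ is an equivalence.

Therefore $LE\to LB$ is an $F$-bundle whose pullback to $B$ is the universal one. Its classifying map $LB\to B$ is a retraction of $B\to LB$. So $B$ is a retract of a motivic space, and is motivic.

(ii) This follows from (i) and Lemma \ref{lem:pullback}.

(iii) Suppose first that $U$ is motivic. Then $L_U=L$, so \eqref{eq:mn} becomes an equivalence after applying $L_U$. Since $p$ is a local fibration, $X(c)$ is the homotopy pullback of $X$ along $c$, and $L_UX(c)$ is an $F$-bundle. So the pullback of $BX_\CC\to B\CC$ to $U$ is a weak $F$-bundle.

Every section of $B\CC$ is locally homotopic to a vertex of $\ob(\CC)$, and by (e) every smooth scheme is covered by motivic ones. Hence $BX_\CC\to B\CC$ is a weak $F$-bundle. For general $U$, the result now follows from (ii) and \eqref{eq:mn}.
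\end{proof}

\section{Discrete fibres}\label{sec:kt}
In this section $S=\Spec k$ for an arbitrary field $k$. An $\A^1$-invariant sheaf of groups $G$ acts on itself by isomorphisms, and the square of Theorem \ref{thm:main}(iii) is then the fibre sequence $G\to\ast\to BG$. Its fibre is discrete and already motivic. We show that its motivic homotopy fibre $\Omega LBG$ can nevertheless be any motivic loop space.

\begin{theorem}\label{thm:kt}
For every pointed connected sheaf $Y$ there are an $\A^1$-invariant sheaf of groups $G$ and a pointed motivic equivalence $BG\to Y$.

Moreover, the functor $G\mapsto LBG$ exhibits the $\infty$-category of pointed connected motivic spaces as the localization of the ordinary category of $\A^1$-invariant sheaves of groups at the maps that this functor inverts.
\end{theorem}

As in \cite{kt76}, the proof needs a supply of groups whose classifying spaces become contractible. We first realize $Y$ by a family of groups over an algebraic simplex, in the spirit of the realization functor of \cite[\S 2.3]{mv99}. We then remove the affine lines from this family by passing to a torsor under such a group.

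Call a sheaf of sets $A$ \emph{rigid} if it is $\A^1$-invariant and $A(W)\to A(W')$ is injective for every \'etale map $W'\to W$ of connected smooth schemes. The schemes in (e) are rigid. Rigid sheaves are closed under subsheaves, products, coproducts and increasing unions, and a bundle with rigid base and fibre is rigid.

Let $\cG\to Z$ be a group object over a sheaf of sets $Z$, and let $B_Z\cG\to Z$ be its fibrewise classifying space. On stalks, the cofibre of the section $Z\to B_Z\cG$ is a wedge of classifying spaces. So this cofibre is $B\Lambda$, where $\Lambda$ is the sheaf associated to the presheaf of free products
\begin{equation}\label{eq:free}
W\longmapsto \mathop{\ast}_{z\in Z(W)}\cG_z(W)\qquad(W\text{ connected}).
\end{equation}

\begin{lemma}\label{lem:words}
If $Z$ and $\cG$ are rigid, then so is $\Lambda$. For $z\in Z(k)$ the map $\cG_z\to\Lambda$ is injective, and $\Lambda/\cG_z$ is rigid.
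\end{lemma}
\begin{proof}
An element of \eqref{eq:free} is a reduced word: a sequence of sections of $\cG$, none of them a unit, such that consecutive ones lie over different sections of $Z$. By rigidity, a reduced word stays reduced under \'etale maps of connected schemes. Any two members of a Nisnevich cover of $W$ overlap. So compatible words on such a cover have the same length and glue letter by letter. Thus \eqref{eq:free} already computes $\Lambda(W)$, and rigidity can be checked letter by letter. The same argument applies to $\Lambda/\cG_z$, whose sections are the reduced words that do not end in a letter over $z$.
\end{proof}

In particular, the free sheaf of groups on a rigid sheaf $Z$ is rigid, and its sections over a connected $W$ form the free group on $Z(W)$.

We need a twisted form of this construction. Let $\cG\to X$ be a group object over a sheaf of sets, and let $\widetilde X\to X$ be a torsor under a sheaf of groups $P$. Suppose that $P$, $\widetilde X$ and $\widetilde\cG=\cG\times_X\widetilde X$ are rigid. The pushout of $B_X\cG\leftarrow X\to BP$ retracts onto $BP$, and the fibre of this retraction is the cofibre of $\widetilde X\to B_{\widetilde X}\widetilde\cG$. Hence
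\begin{equation}\label{eq:twist}
B_X\cG\cup_XBP\simeq B(\Lambda\rtimes P),
\end{equation}
where $\Lambda$ is formed from $\widetilde\cG\to\widetilde X$. The group $\Lambda\rtimes P$ is rigid by Lemma \ref{lem:words}.

\begin{lemma}\label{lem:P}
There is a rigid sheaf of groups $P$ with $LBP\simeq\ast$, together with a $P$-torsor $\widetilde A\to\A^1$ whose total space is rigid.
\end{lemma}
\begin{proof}
We first ignore the condition on $LBP$. Cover $\A^1$ by $U_0=\A^1\setminus\{1\}$ and $U_1=\A^1\setminus\{0\}$, with intersection $U_{01}$. Let $P_0$ be the free sheaf of groups on $U_{01}$, and let $\widetilde A_0$ be the torsor defined by the tautological cocycle $U_{01}\to P_0$.

Suppose that a nonconstant polynomial $\phi\colon\A^1_K\to\A^1$, over a finitely generated field $K$, lifts to $\widetilde A_0$. Then the generator $\phi$ of the free group $P_0(\phi^{-1}U_{01})$ is a product of elements of $P_0(\phi^{-1}U_0)$ and $P_0(\phi^{-1}U_1)$, and it must occur as a letter in one of them. So $\phi$ maps some $\phi^{-1}U_i$ into $U_{01}$. It therefore omits the value $0$ or $1$, which is impossible. Hence every map $\A^1\times W\to\widetilde A_0$ lies over a map $W\to\A^1$. Since $P_0$ is rigid, it follows that $\widetilde A_0$ is rigid. Fix a $k$-point $\tilde0$ of $\widetilde A_0$ above $0$.

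Now let $G$ be any rigid sheaf of groups. Let $\cG\to\A^1$ be the quotient of $G\times\A^1$ whose fibre over $x\in\A^1(W)$, for $W$ connected, is trivial if $x$ is identically $1$ and is $G(W)$ otherwise. Its pullback to $\widetilde A_0$ is rigid. So \eqref{eq:twist} gives a rigid group $MG=\Lambda\rtimes P_0$. It contains $G$ as the fibre over $\tilde0$, and $MG/G\cong P_0\times\Lambda/G$ is rigid. The composite $BG\times\A^1\to B_{\A^1}\cG\to BMG$ is an $\A^1$-homotopy from this inclusion to a constant map.

Put $P_n=M^nP_0$ and $P=\bigcup P_n$. Each map $LBP_n\to LBP_{n+1}$ factors through a point, so $LBP\simeq\ast$. The induced torsor $\widetilde A_n=\widetilde A_0\times^{P_0}P_n$ is an $\widetilde A_{n-1}$-bundle over the rigid sheaf $P_{n-1}\backslash P_n$. By induction it is rigid, and we take $\widetilde A=\bigcup\widetilde A_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kt}]
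Simplicial sheaves of groups present the pointed connected sheaves, by $K\mapsto|BK|$; see \cite[Chapter 9]{jar15}. We construct a functor $T$ from simplicial sheaves of groups to rigid sheaves of groups, with a natural pointed motivic equivalence $BT(K)\to|BK|$.

Consider the comonad sending a sheaf of groups $G$ to the free sheaf of groups on $\coprod_{U\to G}U$, where $U$ runs over a skeleton of the rigid smooth schemes. Its bar resolution is an equivalence on sections over each such $U$, and hence a local equivalence by (e). Resolve $K$ in each degree and take the diagonal. This replaces $K$, functorially, by a simplicial group all of whose terms are rigid.

Let $X$ be the sheaf of finitely supported sequences $(t_0,t_1,\dots)$ in $\A^1$ with sum $1$. It is the union of the algebraic simplices $\Delta^I$, for nonempty finite $I\subseteq\mathbb{N}$. Regard $I$ as a finite ordinal, so that $K_I$ is defined and contravariant in $I$. For $W$ connected and $x\in X(W)$, let $\supp x$ be the set of $i$ with $t_i\neq0$ in $\mathcal{O}(W)$. Define a group object $\cG\to X$ by
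\[
\cG_x(W)=K_{\supp x}(W).
\]
Restriction along $W'\to W$ may shrink the support, in which case we apply the corresponding face map.

The maps $K_I\times\Delta^I\to\cG$ induce a map from the homotopy coend $\int^I BK_I\times\Delta^I$ to $B_X\cG$. It is an equivalence. Indeed, at a point $x$ of a stalk of $X$, the sets $I$ with $x\in\Delta^I$ are those containing $\supp x$, so the fibre of the coend over $x$ is $BK_{\supp x}$ by the co-Yoneda lemma. Collapsing the simplices then gives a pointed motivic equivalence
\begin{equation}\label{eq:real}
B_X\cG/X\simeq\int^IBK_I\wedge\Delta^I_+\longrightarrow\colim_I BK_I\simeq|BK|.
\end{equation}
The last equivalence holds by cofinality \cite[Lemma 1.2.4.17]{lur17}.

Take $P$ and $\widetilde A$ as in Lemma \ref{lem:P}, with a $k$-point $\tilde0$ above $0$. The group $P'=\bigcup_nP^n$ is rigid and $LBP'\simeq\ast$. Let $\widetilde X$ be the sheaf of sequences in $\widetilde A$ which lie over $X$ and are eventually equal to $\tilde0$. It is a $P'$-torsor over $X$. Both $\widetilde X$ and $\cG\times_X\widetilde X$ are rigid, the latter because the $K_I$ are rigid and supports do not change under dominant maps. So \eqref{eq:twist} defines a rigid group $T(K)$ with
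\[
BT(K)=B_X\cG\cup_XBP'.
\]
Collapsing $BP'$ is a motivic equivalence onto $B_X\cG/X$. Its composite with \eqref{eq:real} is the required map $BT(K)\to|BK|$. This proves the first assertion.

Since $L$ preserves connected sheaves, the pointed connected motivic spaces form the localization of simplicial sheaves of groups at the maps inverted by $L|B(-)|$. Let $\iota$ be the inclusion of the $\A^1$-invariant sheaves of groups as constant simplicial objects. Both $\iota$ and $T$ descend to the localizations, and we have just shown that $\iota T$ becomes equivalent to the identity. For $K=\iota G$, the pointed map $BT(\iota G)\to BG$ is a natural homomorphism $T\iota G\to G$ inverted by $LB$. So $T\iota$ becomes equivalent to the identity as well.
\end{proof}

\section{Examples}\label{sec:ex}
Again $S$ is as in Section \ref{sec:bundles}. For $S=\Spec\Z$, the word $d$-connected below means simply connected.

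\begin{example}[Puppe's theorem]\label{ex:puppe}
Let $Y\to X$ be a natural transformation between diagrams of motivic spaces whose naturality squares are cartesian. Suppose that each $Y_i\to X_i$ is an $F$-bundle, with $F$ as in Theorem \ref{thm:main}. Then each square
\[
\xymatrix{Y_i\ar[r]\ar[d] & L\colim Y\ar[d]\\ X_i\ar[r] & L\colim X}
\]
is cartesian. Indeed, by descent for sheaves \cite{rez98, mn18} the square is cartesian before applying $L$. In particular $\colim Y\to\colim X$ is an $F$-bundle, and Theorem \ref{thm:main}(ii) applies. So motivic spaces over $S$ satisfy the descent axiom of an $\infty$-topos for such bundles.
\end{example}

\begin{example}[Loop spaces and the James construction]\label{ex:loops}
For a pointed $(d+1)$-connected sheaf $Y$, apply the theorem to $\ast\to Y$. This gives
\[
L\Omega Y\simeq\Omega LY.
\]
Equivalently, $LM\simeq\Omega LBM$ for every $d$-connected sheaf of simplicial monoids $M$. Taking for $M$ the James construction on a pointed $d$-connected sheaf $Y$, we get $LJ(Y)\simeq\Omega L\Sigma Y$.
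\end{example}

\begin{example}[Infinite loop spaces]
Let $E$ be a $(d+1)$-connective sheaf of spectra. By Example \ref{ex:loops}, the motivic spaces $L\Omega^\infty\Sigma^nE$ form an $\Omega$-spectrum. This is therefore the motivic localization $LE$ of $E$, and
\[
L\Omega^\infty E\simeq\Omega^\infty LE.
\]
For instance, if $A$ is a sheaf of abelian groups and $n>d$, then the unstable localization of $K(A,n)$ is computed by the stable localization of the Eilenberg--Mac Lane spectrum of $A$.
\end{example}

\begin{example}[The Blakers--Massey and Freudenthal theorems]\label{ex:bm}
Let $A$ be a pointed connected sheaf. Let $A\to B$ be $m$-connective and $A\to C$ be $n$-connective, with $m\geq1$ and $n\geq d+1$, and let $D$ be the pushout. Then
\[
LA\longrightarrow LB\times_{LD}LC
\]
is $(m+n-1-d)$-connective.

Indeed, $B\to D$ is a bundle with $d$-connected fibre, so the target is the connected sheaf $L(B\times_DC)$. The map $A\to B\times_DC$ is $(m+n-1)$-connective, by the classical theorem applied to stalks. By Lemma \ref{lem:weak}(ii) the fibre of its localization is weakly $(m+n-1)$-connective, and Corollary \ref{cor:conn} gives the claim.

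In particular, if $Y$ is pointed and $n$-connective with $n\geq d+1$, then $LY\to\Omega L\Sigma Y$ is $(2n-1-d)$-connective. Over $\Spec\Z$, for example, the sphere $\A^r\setminus0$ is motivically equivalent to $S^{r-1}\wedge\Gm^{\wedge r}$, so its suspension map is $(2r-4)$-connective for $r\geq3$.
\end{example}

\end{document}
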